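\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corx}[theoremx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Proper Power Relators in Free Products with Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=*_\lambda G_\lambda$ be a free product of arbitrary groups, let $w\in G$ be
conjugate into no factor, and let $m\ge2$. We prove the Freiheitssatz for
$G/\ncl{w^m}$ unless $w$ is an alternating product of torsion elements from two
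conjugates of factors. Consequently, a free product of three nontrivial groups is
never the normal closure of a proper power.
\end{abstract}
\maketitle

\section{Introduction}
Let $G=*_\lambda G_\lambda$ be a free product of nontrivial groups. An element
$w\in G$ is \emph{hyperbolic} if it is not conjugate into a factor, and it
\emph{involves} the factors that appear in its cyclically reduced form. We call a
hyperbolic element \emph{exceptional} if it can be written as
$$w=a_1b_1a_2b_2\cdots a_rb_r,\qquad a_i\in K,\quad b_i\in K',$$
where $K$ and $K'$ are conjugates of factors and all the $a_i$ and $b_i$ have finite
order.

Howie's conjecture (\cite[Problem 6.2]{HowGen}; see also \cite{Chen}) predicts that
every factor embeds in $G/\ncl{w^m}$ when $w$ is hyperbolic and $m\ge2$. Gordon's
conjecture \cite[Conjecture 9.5]{Gor} predicts that $G$ is not the normal closure of
one element when there are at least three factors.

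\subsection{Main results}
We prove Howie's conjecture for all elements that are not exceptional, in the stronger
form that Magnus's Freiheitssatz takes.

\begin{theoremx}\label{main}
Let $w\in G=*_\lambda G_\lambda$ be hyperbolic and not exceptional, and let $m\ge2$.
If $w$ involves $G_\nu$, then $*_{\lambda\ne\nu}G_\lambda$ embeds in $G/\ncl{w^m}$.
In particular every factor embeds. The image of $w$ has order exactly $m$.
\end{theoremx}

Nothing is assumed about the factors, and the letters of $w$ may have order $2$ or
$3$. An exceptional element lies in the normal closure of two factors, so the next
statement needs no hypothesis on $w$. It settles Gordon's conjecture for proper powers.

\begin{corx}\label{three}
For every $w\in G$ and every $m\ge2$, all but at most two of the factors embed in
$G/\ncl{w^m}$. Hence a free product of three or more nontrivial groups is not the
normal closure of a proper power.
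\end{corx}

Both results come from an estimate for surfaces. The terms in its statement are
defined in Section \ref{sec2}.

\begin{theoremx}\label{gap}
Let $w\in G$ be hyperbolic, not exceptional and not a proper power. Let $S$ be a
boundary-incompressible $w$-surface whose other boundary components are conjugate into
factors. Then
$$-\chi(S)\ge\frac12\deg(S).$$
\end{theoremx}

The constant is sharp, and the estimate can fail for exceptional elements
(Remark \ref{sharp}). We do not prove Howie's conjecture for exceptional elements.
They include every word in two factors whose letters all have finite order.

Howie \cite{HowHigh} proved his conjecture for $m\ge4$, and Duncan--Howie
\cite{DHsurvey} proved it for $m=3$ when no letter has order $2$; see also \cite{Chi}.
The main new case here is therefore $m=2$. For squares the conjecture was known for
cyclic factors (Baumslag--Morgan--Shalen \cite{BMS}), for subgroups of
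$\mathrm{PSL}_2(\mathbb C)$ (Fine--Howie--Rosenberger \cite{FHR}), and for
left-orderable factors, where even $m=1$ is allowed (Chen--Lodha \cite{CL}). For
$w\in A*\Z$ of exponent sum $1$, Klyachko--Lurye \cite{KL} showed that $A$ embeds, and
Chen \cite{Chen} proved the inequality of Theorem \ref{gap} for surfaces relative to
$A$. That $A$ embeds for every nonzero exponent sum now follows from \cite{OAI}.
Theorem \ref{main} makes no homological assumption, and applies for instance to
$A_5*A_5*A_5$. Gordon's conjecture is known for cyclic factors (Howie \cite{HowSW})
and for some short words (Chinyere--Howie \cite{CH}).

Arguments with pictures often rely on a subword that occurs in only one position of the
relator, as in Duncan--Howie \cite{DHW}. We look instead for an action of $G$ on a
generalized tree in which some \emph{turn at a trivalent vertex} occurs exactly once
per period on the axis of $w$. To find it, we slide an edge along paths that may cross
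translates of that same edge. The resulting trees need not be simplicial.

\subsection{Contents of paper}
Section \ref{sec2} introduces protrees and markers, and bounds the complexity of a
surface given a marker of multiplicity one. Section \ref{sec3} describes two moves on
protrees. Section \ref{sec4} uses them to reduce the multiplicity of a marker to one,
and then deduces the results above.

\section{Protrees and surfaces}\label{sec2}
We use the protrees of Dunwoody \cite{Dun}. A \emph{protree} is a partially ordered
set of (oriented) \emph{edges} with an order-reversing involution $e\mapsto\bar e$,
such that $e$ and $\bar e$ are distinct and incomparable, and for $f\ne e,\bar e$
exactly one of
$$e<f,\qquad e<\bar f,\qquad \bar e<f,\qquad \bar e<\bar f$$
holds. In a simplicial tree, $e<f$ means that some geodesic crosses $e$ and later $f$.

A \emph{vertex} is a downward closed set of edges that contains exactly one member of
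each pair $e,\bar e$. We think of these as the edges pointing towards it. The
endpoints of $e$ are $t(e)=\{e\}\cup\{f: f<e\text{ or }f<\bar e\}$ and
$o(e)=t(\bar e)$. The \emph{segment} $[x,y]$ is the set $y\setminus x$. It is totally
ordered and may be infinite. Viewed as signed indicator functions on edges, segments
satisfy $[x,y]+[y,z]=[x,z]$. Every division of a segment into an initial and a final
part takes place at a vertex, and any three vertices span a possibly degenerate tripod.

Two nonempty segments starting at $x$ have the same \emph{direction} if they share an
edge. A direction need not have a first edge. If it does, we name it by that edge. A
\emph{turn} is an unordered pair of distinct directions at a vertex. A segment takes a
turn at each interior vertex, and a finite concatenation of segments that does not
backtrack at any junction is a segment.

From now on, a \emph{tree} is a protree on which $G$ acts without inversions and with
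left-orderable edge stabilizers, together with an equivariant injection of
$\bigsqcup_\lambda G/G_\lambda$ into its vertices. The vertices in the image are the
\emph{base points}. Their stabilizers are the conjugates of the factors. The
\emph{named points} are the base points and the endpoints of edges.

\begin{lemma}\label{order}
In a tree, the stabilizer of a direction is left-orderable. A nontrivial element of
finite order fixes exactly one vertex, and this is a base point.
\end{lemma}
\begin{proof}
Let $H$ stabilize the direction of a segment $C$. Take an ultrafilter on $C$ containing
all its nonempty initial parts. For $h,h'\in H$, the edges $hf$ and $h'f$ are
comparable for almost all $f\in C$. Put $h\preceq h'$ if $hf\le h'f$ for almost all $f$.
This is a left-invariant total preorder. The class of $1$ is a subgroup whose finitely
generated subgroups fix edges, so it is left-orderable. Hence so is $H$.

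An element of finite order is conjugate into a factor, so it fixes a base point. If it
fixes a second vertex, then it fixes a direction and is trivial.
\end{proof}

\begin{definition}
A \emph{marker} in a tree is a vertex $v$ with a chosen turn at $v$, whose translates
are called \emph{marked}, such that:
\begin{enumerate}
\item $v$ has trivial stabilizer and exactly three directions, each with a first edge;
\item for any named points $x,y$, the number $\mu(x,y)$ of marked turns of $[x,y]$ is
finite.
\end{enumerate}
A segment with no marked turn is \emph{legal}. If $f<wf$ for some edge $f$, the union
of the segments from $w^{-n}f$ to $w^nf$ is an \emph{axis} of $w$. A \emph{$w$-marker}
is a tree with a marker and an axis of $w$ that takes $k\ge1$ marked turns per period.
We call $k$ its \emph{multiplicity}.
\end{definition}

If $\mu$ counts the turns from any given set, then the tripod on $x,y,z$ shows that
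\begin{equation}\label{subadd}
\mu(x,z)\le\mu(x,y)+\mu(y,z)+1.
\end{equation}

For surfaces we follow \cite{Chen,CL}. A \emph{$w$-surface} is a compact connected
oriented surface $S$ with a map to $K(G,1)$, in which $n\ge1$ boundary components
represent conjugates of $w^{a_1},\dots,w^{a_n}$ with $a_i\ne0$. We call these the
$w$-boundaries and put $\deg(S)=\sum|a_i|$. There may be other boundary components. The
surface is \emph{boundary-compressible} if an embedded arc joins two $w$-boundaries
which, when based along the arc, represent $gw^ag^{-1}$ and $gw^{a'}g^{-1}$ with
$aa'<0$. Cutting along such an arc merges them into one component, representing a
conjugate of $w^{a+a'}$.

The next lemma is a count of branch points, in the spirit of Gaboriau--Levitt
\cite{GL}.

\begin{lemma}\label{count}
Suppose that there is a $w$-marker of multiplicity one. Let $S$ be a
boundary-incompressible $w$-surface whose other boundary components represent the
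conjugacy classes of $r_1,\dots,r_s$. Then for any base points $p_1,\dots,p_s$,
$$\deg(S)\le-2\chi(S)+\sum_{j:\ r_jp_j\ne p_j}\bigl(1+\mu(p_j,r_jp_j)\bigr).$$
\end{lemma}
\begin{proof}
Let $\ell$ be the axis. After translating $v$, its marked turns are at the vertices
$w^iv$. Since $v$ has trivial stabilizer, $g\ell$ and $g'\ell$ share a marked turn only
if $g\langle w\rangle=g'\langle w\rangle$. Subdividing edges if necessary, choose a
named point $x\notin Gv$ on $\ell$.

Triangulate $S$ with one vertex on each boundary component and no other vertices,
allowing identifications among the sides of a triangle. There are $n+s-2\chi(S)$
triangles, and none has two boundary edges. Fix a large integer $N$, and map the
vertices of the universal cover $\widetilde S$ equivariantly to the tree as follows. A
boundary line with holonomy $gw^{a_i}g^{-1}$ has its vertices sent to the points
$gw^{N+ja_i}x$, $j\in\Z$. A boundary line with holonomy $gr_jg^{-1}$ has its vertices
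sent to the points $gr_j^ip_j$, $i\in\Z$. No vertex is sent into $Gv$.

Each triangle now determines a tripod, up to translation. Call the triangle
\emph{special} if the center of this tripod is in $Gv$. A triangle containing the
boundary edge of an $r_j$ that fixes $p_j$ is not special.

\begin{claim}
For large $N$, no triangle containing a $w$-boundary edge is special.
\end{claim}
\begin{proof}
The vertices of a lift of such a triangle go to $gw^Nx$, $gw^{N+a}x$ and a third point
$y_N$. If the triangle is special, the projection of $y_N$ to $g\ell$ lies strictly
between the first two points. Suppose that this happens for infinitely many $N$. Then
$y_N$ is not constant, so $y_N=g'w^Nx$ for some $g'$. Moreover, $g'\ell$ contains a
full period of $g\ell$. Thus $g'\in g\langle w\rangle$, and the center of the tripod is
$y_N\notin Gv$, a contradiction.
\end{proof}

On each edge of the triangulation place one point for each marked turn of the
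corresponding segment. In each triangle, a marked turn inside a leg of the tripod gives
points on two sides, and we join these pairs by disjoint arcs. This uses all the points
unless the triangle is special. In that case exactly one side takes the marked turn at
the center, and we join its point to an interior point of the triangle.

We obtain an embedded $1$-manifold in $S$. Each component of its lift is labeled by a
single marked turn, and is co-oriented by the two directions of that turn. Suppose that
a component joins two points on $w$-boundaries. The two translates of $\ell$ at the ends
of its lift share a marked turn, so they belong to the same coset of $\langle w\rangle$.
Since $S$ is oriented, $\partial S$ crosses the two ends of the component in opposite
senses, so the two exponents have opposite signs. This makes $S$
boundary-compressible.

Hence the $\deg(S)$ components that start on $w$-boundaries end in distinct special
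triangles or at distinct points of the other boundary components. Counting these gives
the inequality.
\end{proof}

\section{Blow-ups and slides}\label{sec3}
We may \emph{collapse} an invariant set of edges by deleting it from the protree.
Conversely, we may \emph{blow up} the orbit of a vertex $b$. This means that we replace
$b$ by a protree on which $\Stab(b)$ acts, attach the directions at $b$ equivariantly
to its vertices, and do the same at every translate of $b$.

\begin{lemma}\label{blow}
Let $e$ be an edge of a tree with trivial stabilizer, and let $d\ne\bar e$ be a
direction at $b=t(e)$. If $d=g\bar e$, assume that $g$ has infinite order and put
$H=\langle g\rangle$. Otherwise put $H=\Stab(d)$. Suppose that the translates of the
turns
\begin{equation}\label{turns}
\{\bar e,d\}\quad\text{and}\quad\{\bar e,h\bar e\}\quad(1\ne h\in H)
\end{equation}
occur finitely often on each segment between named points. Then there is a blow-up of
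$Gb$ with a marker, in which each of these turns becomes a path with exactly one marked
turn and every other turn becomes a legal path.
\end{lemma}
\begin{proof}
Choose a left order on $H$, with $g>1$ in the first case. This is possible by Lemma
\ref{order}. Form an \emph{arm}, which is a chain consisting of one edge fixed by $H$,
followed by pairs of edges $\rho_h,\delta_h$ arranged in the order of $h\in H$. Let
$u_h=t(\rho_h)=o(\delta_h)$. Attach $h\bar e$ at $u_h$. In the second case, also attach
$d$ at the far end of the arm.

Replace $b$ by a star with one translate of this arm for each coset of $H$ in
$\Stab(b)$. Attach all remaining directions to the center, which we continue to call
$b$. The vertex $u_1$ with the turn $\{\bar e,\delta_1\}$ is the required marker.
\end{proof}

We also need limits. In the next lemma, each element of a fixed set $X$ labels a vertex
in each of the protrees.

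\begin{lemma}\label{limit}
Let $(T_i)$ be a directed family of protree structures on one set of edges. Suppose that
each edge has an endpoint whose label in $X$ does not depend on $i$. Suppose also that
any two elements of $X$ are joined by a fixed finite sequence of segments, with
endpoints in $X$, that only gain edges as $i$ increases. Then the order relations and
the labeled vertices converge pointwise to those of a protree.

Let $p,q\in X$. If $[p,q]$ has a first edge in every $T_i$, and an edge that starts at
$p$ continues to do so as $i$ increases, then $[p,q]$ begins with one of these edges in
the limit.
\end{lemma}
\begin{proof}
By additivity, the coefficient of a given edge in a given segment $[x,y]$, $x,y\in X$,
is eventually constant. So it is eventually settled whether an edge points towards a
given element of $X$, and hence whether it points towards another edge. This determines
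the order. Each axiom involves finitely many edges, so it passes to the limit.

For the last assertion, write $[p,q]$ as a finite sum of increasing segments. The limit
of each contains at most two edges incident to $p$. Thus the first edge of $[p,q]$ ranges
over a finite set, on which the coefficients are eventually constant.
\end{proof}

Now let $v$ be a marker in $T$ with directions $\bar e,\delta,\varepsilon$ and marked
turn $\{\bar e,\delta\}$, and assume that $o(e)\notin Gv$. Let $\gamma=[v,z]$ be a
legal segment that begins with $\delta$ and ends at a named point $z\notin Gv$. For a
finite set $F\subset G$, form $T_F$ by detaching the terminal end of $ge$ from $gv$ and
attaching it at $gz$, for every $g\in F$. Call a segment of $T_F$ \emph{legal} if it
takes no marked turn at a vertex $gv$ with $g\notin F$.

\begin{lemma}\label{slide}
Each $T_F$ is a protree, and the $T_F$ converge to a $G$-invariant protree $T'$. For
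segments between named points of $T$, the following hold.
\begin{enumerate}
\item A legal segment of $T_F$ only gains edges as $F$ increases.
\item If $[x,y]$ is legal in $T$ and crosses $ge$ in $T'$, then in $T'$ it contains the
whole segment between $gz$ and $gv$, next to the terminal end of $ge$.
\item Suppose that $p\notin Gv$, and that every segment of $T$ from $p$ to another named
point has a first edge. Then in $T'$ each such segment begins with an edge that started
at $p$ in $T$ or, if $p\in Gz$, with a translate of $\bar e$.
\end{enumerate}
\end{lemma}
\begin{proof}
We add elements to $F$ one at a time, and show that legal segments stay legal and change
only by insertions. In particular, each $[gv,gz]$ stays legal and begins with $g\delta$.

Suppose that we add $g$. Since $[gv,gz]$ begins with $g\delta$, the vertex $gz$ is not
in the branch that we detach. So the result is a protree. A segment that does not cross
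$ge$ is unchanged. A legal segment that crosses $ge$ towards $gv$ either ends there or
continues along $g\varepsilon$. We insert $[gz,gv]$ after $ge$. There is no backtracking
at $gz$, where $g\bar e$ is a new direction. There is none at $gv$, since
$\delta\ne\varepsilon$. The new segment is legal, because the inserted one is legal and
$z\notin Gv$.

This proves (1), and (2) follows by the same induction. Every segment between named
points is a finite concatenation of legal ones, so Lemma \ref{limit} gives the limit and
(3). The limit is invariant because $gT_F=T_{gF}$.
\end{proof}

We say that $T'$ is obtained by \emph{sliding} $e$ along $\gamma$.

\section{Markers of multiplicity one}\label{sec4}
The main results will follow from Lemma \ref{count} and induction on the multiplicity.
The inductive step is the following theorem.

\begin{theorem}\label{reduce}
Let $w$ be hyperbolic, not exceptional and not a proper power. Given a $w$-marker of
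multiplicity $k\ge2$ with counting function $\mu$, there is a $w$-marker of smaller
multiplicity whose counting function satisfies $\mu'(p,q)\le\mu(p,q)$ for all base
points $p,q$.
\end{theorem}

We call such a $w$-marker an \emph{improvement}. To find one, we slide an edge of the
marked turn for as long as all $k$ occurrences of that turn continue in the same way.

\begin{proof}
First insert an edge at the start of every direction at every base point. This is
allowed by Lemma \ref{order}. Then subdivide all edges. In the resulting tree $T_0$, no
edge has both endpoints among the base points and the translates of $v$. Call the edges
that start at base points \emph{collars}.

Let the directions at $v$ be $\bar e,\delta,\varepsilon$, with marked turn
$\{\bar e,\delta\}$. After translating $v$, the marked turns of the axis occur in order
at vertices $g_iv$, $i\in\Z$, where $g_0=1$ and $g_{i+k}=wg_i$. Call the edges
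$e_i=g_ie$ \emph{distinguished}.

\medskip\noindent\textbf{The construction.}
We define trees $T_\alpha$, indexed by ordinals, on the same $G$-set of edges. The named
points of $T_0$ label vertices of each $T_\alpha$. Every edge keeps its labeled
endpoints, except that the terminal ends of the translates of $e$ move.

In $T_\alpha$, let $b=t(e)$ and let $\varphi$ be the direction at $b$ that contains
$\varepsilon$. The translates of the turns $\{\bar e,d\}$ with $d\ne\varphi$ are called
\emph{active}. In $T_0$ these are the marked turns. We maintain four properties.
\begin{enumerate}
\item[(a)] A legal segment between named points of $T_0$ only gains edges as $\alpha$
increases, and never has an active turn.
\item[(b)] The $e_i$ lie on an axis of $w$, with the same order and orientations as in
$T_0$. The turn of this axis at $t(e_i)$ is $g_i\{\bar e,d_i\}$ with $d_i\ne\varphi$.
\item[(c)] Each base point is distinct from the other labeled points. If $b$ is not a
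base point, then every segment from a base point to another named point begins with a
collar.
\item[(d)] If $\alpha=\beta+1$, there is an edge $f_\beta$ in the direction $\varphi$,
pointing towards $b$, such that any gap containing a translate $he$ also contains
$hf_\beta$.
\end{enumerate}
Here a \emph{gap} is the part of the axis strictly between two consecutive distinguished
edges, and containment disregards orientation.

By (a) and \eqref{subadd}, a segment between named points of $T_0$ has at most as many
active turns in $T_\alpha$ as it had marked turns in $T_0$. In particular, the axis has
at most $k$ active turns per period. If $\{\bar e,d\}$ is active, then all the turns in
\eqref{turns} are active, since $H$ has no involutions. Therefore:
\begin{quote}
$(*)$ Applying Lemma \ref{blow} to an active turn of the axis gives an improvement,
provided that the turns \eqref{turns} occur fewer than $k$ times per period.
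\end{quote}

\begin{claim}\label{chord}
Suppose that $d_i=g\bar e$ and that $g_ige$ is not distinguished. Then $g$ has infinite
order. Moreover, there is no $j$ such that $d_j=g^{-1}\bar e$ and $g_jg^{-1}e$ is not
distinguished.
\end{claim}
\begin{proof}
The edge $g_ige$ lies in a gap, and its terminal vertex is an end of that gap. This is
impossible for $\alpha=0$, and by (d) it is impossible when $\alpha$ is a successor. So
$\alpha$ is a limit, and the edge lies in this gap at all sufficiently late stages
$\beta+1<\alpha$. By (d), at such a stage $gf_\beta$ lies between $b$ and $ge$ and points
away from $b$. By (b), it is not in the direction $\varphi$. Hence $f_\beta<gf_\beta$ in
$T_{\beta+1}$. This shows that $g$ has infinite order, and the same inequality cannot
hold for $g^{-1}$.
\end{proof}

We stop the construction as soon as one of the following holds.
\begin{enumerate}
\item[(S1)] Two distinguished edges have the same terminal vertex.
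\item[(S2)] The directions $d_i$ are not all equal.
\item[(S3)] The terminal vertex of one distinguished edge is the initial vertex of
another.
\end{enumerate}
We will arrange that $b$ can be a base point only at the last stage, and only if (S1) or
(S2) holds there.

\medskip\noindent\textbf{Successor stages.}
Suppose that we have not stopped at $T_\alpha$. Then all the $d_i$ equal one direction
$d$, and the turns at the $t(e_i)$ are all the active turns of the axis. By Claim
\ref{chord}, we can apply Lemma \ref{blow} to $\{\bar e,d\}$. Call the new edges
\emph{auxiliary}, and write $u=u_1$. The marked turns of the axis are now exactly those
at the vertices $g_iu=t(e_i)$.

We choose a segment $\gamma=[u,z]$ that begins with $\delta_1$, contains a non-auxiliary
edge $f_\alpha$, and has $z\notin Gu$. We require that each $g_i\gamma$ lies in a gap,
and that no two of the $g_i\gamma$ share an edge.
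\begin{itemize}
\item If $d$ has a first edge, take it as $f_\alpha$, and let $\gamma$ run through it.
If $f_\alpha\in Ge$, continue through the next edge of the axis, which is a translate of
$\bar\rho_1$; in this case $H=1$. The $g_i\gamma$ lie in gaps because (S1) and (S3) fail.
No edge of $\gamma$ is a translate of the reverse of an edge of $\gamma$, so two copies
that start at opposite ends of a gap share no edge.
\item If $d$ has no first edge, take $\gamma$ to extend a sufficiently short way into
$d$. There are only finitely many gaps modulo $w$.
\end{itemize}
Suppose that this choice ends at a base point. If all the copies of $\gamma$ continue
along the corresponding copies of one collar, and none of these lies in another copy of
$\gamma$, we add that collar to $\gamma$. Otherwise we leave $\gamma$ as it is. In the
latter case, (S1) or (S2) will hold at the next stage.

The segment $\gamma$ is legal, since its translates lie in gaps. Slide $e$ along
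$\gamma$ and collapse the auxiliary edges to obtain $T_{\alpha+1}$. The slide does not
alter the arms, which contain no translate of $e$. So the labeled endpoints are as
required.

A segment with no active turn is legal in the blow-up. By Lemma \ref{slide}, it only
gains edges, and each of its crossings of a translate $he$ is now followed by the
segment from $hz$ back to $hu$. This applies in particular to the segment from $e$ to
$\varepsilon$. So the new direction $\varphi$ is the one containing $f_\alpha$, and (a)
follows. The segment from $e$ to $\varepsilon$ has gained the edge $\bar f_\alpha$,
which it did not contain before because $d\ne\varphi$.

For (b), take any finite number of periods of the axis, and let $F$ consist of the $g_i$
that occur there. Deleting the $g_i\gamma$ from this part of the axis leaves a legal
segment of $T_F$. The path that starts with $g_i\gamma$ and then follows this new
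segment through the next distinguished edge is also a legal segment of $T_F$. By Lemma
\ref{slide}(1), both persist in the limit. The first shows that the $e_i$ keep their
order and orientations, and the second shows that the new $d_i$ differs from the new
$\varphi$.

Each new gap comes from the legal segment that remains of the old gap once the copies of
$\gamma$ are deleted. So (d) follows from Lemma \ref{slide}(2). Finally, (c) follows
from Lemma \ref{slide}(3), since no auxiliary edge starts at a base point.

\medskip\noindent\textbf{Limit stages.}
By (a), we can define $T_\alpha$ by Lemma \ref{limit}. The last part of that lemma gives
(c), and shows that $b$ is not a base point.

If a segment as in (a) crosses $he$, then it does so at some earlier successor stage.
At that stage it shares an edge beyond $he$ with the segment from $he$ to $h\varepsilon$.
Both segments keep this edge, so (a) holds in the limit. If $d_i=\varphi$ in the limit,
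then an edge witnesses this, and it does so at all late earlier stages. This contradicts
(b) at those stages. So (b) holds as well.

The segment from $e$ to $\varepsilon$ gains an edge at every step, and the set of edges
is fixed. Hence the construction stops.

\begin{claim}\label{end}
Either there is an improvement, or there is a conjugate $K$ of a factor with the
following property. For every $i$, if $e_j$ is the neighboring distinguished edge towards
which $e_i$ points, then $e_j$ points towards $e_i$, and $g_i^{-1}g_j$ is an element of
finite order in $K$.
\end{claim}
\begin{proof}
We work in the last tree.

\emph{Suppose that (S1) holds}, say for $e_i$ and $e_{i+1}$. The segment from
$g_{i+1}v$ to $wg_iv$ had $k-2$ marked turns in $T_0$, and it contains the part of the
present axis from $e_{i+1}$ to $we_i$. So the axis has at most $k-1$ active turns per
period. By $(*)$ there is an improvement, unless every one of these turns is a translate
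of some $\{\bar e,g\bar e\}$ with $g$ of finite order. In that case both edges of the
turn at each $t(e_i)$ are distinguished, by Claim \ref{chord}. All these elements $g$
fix $b$. By Lemma \ref{order}, $b$ is a base point, and we take $K=\Stab(b)$.

\emph{Suppose that (S2) holds and (S1) fails.} The active turns of the axis are exactly
those at the $t(e_i)$. If no $d_i$ is a translate of $\bar e$, apply Lemma \ref{blow}
with $d=d_0$. Otherwise, among the elements $g$ such that $g\bar e$ is one of the $d_i$,
choose one with $\langle g\rangle$ minimal under inclusion, and take $d=g\bar e$. By
minimality and Claim \ref{chord}, $g$ has infinite order and no other power of $g$
occurs. In either case, the turns \eqref{turns} occur on the axis only at those $i$ with
$d_i=d$. So $(*)$ gives an improvement.

\emph{Suppose that only (S3) holds.} Then every $d_i$ equals $xe$ for one element
$x\in G$, which has infinite order since $e<xe$. Apply Lemma \ref{blow} with $d=xe$ and
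$H=1$. This gives a $w$-marker of multiplicity $k$. The translates of $e$ and $\delta_1$
by $\langle x\rangle$ form a line $\Lambda$, whose stabilizer is $\langle x\rangle$. Its
turns at the vertices $x^nu_1$ are marked, and its side edges are the $x^n\rho_1$.

The axis is not a translate of $\Lambda$, for otherwise $w$ would be conjugate to
$x^{\pm k}$. It has finitely many marked turns per period, so it meets the translates of
$\Lambda$ in finite runs, which it enters and leaves by side edges. A run through $j$
translates of $e$ has $j-1$ marked turns. Let $J$ be the largest value of $j$. By (S3),
we have $J\ge3$.

Collapse the orbits of $e$ and $\delta_1$. The base points stay distinct by (c). A run of
length $j$ becomes a translate of the turn $\{\bar\rho_1,x^j\bar\rho_1\}$. Apply Lemma
\ref{blow} to the edge $\rho_1$ and the direction $x^J\bar\rho_1$. On any segment between
base points, each new marked turn comes from a separate run of length at least $J$, so
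the counts do not increase. The new multiplicity is the number of runs of length $J$ per
period, which lies between $1$ and $k/2$. This is an improvement.
\end{proof}

The two directions of the marked turn play symmetric roles in $T_0$. So Claim \ref{end}
also holds with $\bar\delta$ in place of $e$, with the same elements $g_i$ and some
conjugate $K'$ of a factor. If there is no improvement, then the elements
$g_i^{-1}g_{i+1}$ have finite order and lie alternately in $K$ and $K'$. Their product
over $0\le i<k$ is $w$. Thus $w$ is exceptional, a contradiction.
\end{proof}

It remains to find a marker with which to start.

\begin{lemma}\label{exist}
Let $w$ be hyperbolic, not exceptional and not a proper power. Then there is a
$w$-marker of multiplicity one. If $w$ involves every factor and $\nu$ is given, then we
can choose it together with a base point $p$ so that $\mu(p,rp)=0$ for all
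$r\in *_{\lambda\ne\nu}G_\lambda$.
\end{lemma}
\begin{proof}
By Theorem \ref{reduce}, it is enough to find such a $w$-marker of any multiplicity.

Suppose that there are at least three factors, and let $w$ involve $G_\nu$. Write $G$ as
a tree of groups with trivial edge groups, with the factors at the leaves, and with the
leaf $G_\nu$ adjacent to a trivalent vertex whose group is trivial. In the Bass--Serre
tree, the axis of $w$ takes a turn at a lift of this vertex that uses a lift of the edge
to $G_\nu$. Mark this turn. Let $p$ be the vertex fixed by any other factor. For
$r\in *_{\lambda\ne\nu}G_\lambda$, the segment $[p,rp]$ crosses no lift of the edge to
$G_\nu$, so it is legal.

Suppose that there are two factors. Since $w$ is not exceptional, its cyclically reduced
form has a letter $a$ of infinite order. Apply Lemma \ref{blow} to the corresponding turn
$\{\bar e,a\bar e\}$ in the Bass--Serre tree. Let $p$ be the base point fixed by the
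factor other than $G_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Apply Lemmas \ref{exist} and \ref{count}, choosing each $p_j$ to be fixed by $r_j$.
\end{proof}

\begin{remark}\label{sharp}
Let $a,b,c$ generate the factors of $\Z/2*\Z/2*\Z/2$. The element $w=abc$ is not
exceptional, and $w^2=[ab,cb]$. The corresponding once-punctured torus has $-\chi=1$ and
degree $2$, so Theorem \ref{gap} is sharp. For the exceptional element $w=ab$ of
$\langle a\mid a^2\rangle*\langle b\mid b^3\rangle$, the element $w^6$ is a commutator,
so the inequality fails.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
The factors not involved in $w$ split off from the quotient as free factors, so we may
assume that $w$ involves every factor. A power of an exceptional element is exceptional.
So, after replacing $w$ by its root and increasing $m$, we may also assume that $w$ is
not a proper power. Take the $w$-marker and the base point $p$ of Lemma \ref{exist}.

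Suppose that some $1\ne r\in *_{\lambda\ne\nu}G_\lambda$ lies in $\ncl{w^m}$. Write $r$
as a product of conjugates of nonzero powers of $w^m$, with the number $n$ of terms as
small as possible. This gives a planar $w$-surface $S$ with $n+1$ boundary components.
It is boundary-incompressible, since a compression would decrease $n$. As
$\mu(p,rp)=0$, Lemma \ref{count} gives
$$2n\le mn\le\deg(S)\le 2(n-1)+1,$$
a contradiction. So $*_{\lambda\ne\nu}G_\lambda$ embeds. Since $w$ involves at least two
factors, every factor embeds.

Suppose that the image of $w$ has order less than $m$. Then some product of $n$
conjugates of nonzero powers of $w$ is trivial in $G$, with exactly one exponent not
divisible by $m$. Take $n$ minimal. The corresponding planar surface is again
boundary-incompressible, and Lemma \ref{count} gives $2(n-1)+1\le2(n-2)$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
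If $w$ is hyperbolic and not exceptional, apply Theorem \ref{main}. Otherwise $w$ lies
in the normal closure of at most two factors. Killing these defines a map from
$G/\ncl{w^m}$ onto the free product of the remaining factors, so those factors embed.
\end{proof}

\end{document}
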